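\documentclass{amsart}

\usepackage{url,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{fact}{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\SL}{\textnormal{SL}}
\newcommand{\GL}{\textnormal{GL}}
\newcommand{\Sp}{\textnormal{Sp}}
\newcommand{\Mat}{\textnormal{Mat}}
\newcommand{\Out}{\textnormal{Out}}
\newcommand{\Hom}{\textnormal{Hom}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}
\title[Torsion-free Kazhdan groups with isomorphic factors]
{Finitely presentable, torsion-free groups with Kazhdan's
Property~(T) and isomorphic von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


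\begin{abstract}
We show that Connes' rigidity conjecture fails for torsion-free
groups, and even for arithmetic ones: the Lie group
$\Sp_4(\R)\ltimes\R^4$ has two non-isomorphic torsion-free ICC
lattices with isomorphic von Neumann algebras. The isomorphism
comes from the transformation law of theta functions.

Using block triangular groups in the manner of Cornulier, we then
construct infinitely many pairwise non-isomorphic, finitely
presented, torsion-free, linear ICC Kazhdan groups, all with the
same von Neumann algebra.
\end{abstract}

\maketitle

\section{Introduction}

The von Neumann algebra $L(\Gamma)$ of a countable group $\Gamma$
is the one generated by its left regular representation. It is a
factor exactly when $\Gamma$ is ICC\footnote{A group is ICC if all
its conjugacy classes other than $\{1\}$ are infinite.}. Connes
\cite{Con82} (1982) conjectured that two ICC groups with Kazhdan's
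Property~(T) are isomorphic as soon as their von Neumann algebras
are.

There are two important positive results. Chifan, Ioana, Osin and
Sun \cite{CIOS} constructed Kazhdan groups that are determined by
their von Neumann algebra. For the classical Kazhdan lattices over
local fields of characteristic zero, a positive answer has been
announced in \cite{OAI2}. On the other hand, the conjecture in
its full generality was disproved in 2026 by OpenAI \cite{OAI1}
and by Zhou \cite{Zhou}. These constructions take place in
characteristic~2 and rely on an infinite abelian normal
$2$-subgroup. To our knowledge, the conjecture has remained open
both for torsion-free groups and for lattices in connected Lie
groups.

Cornulier \cite{Cor} answered Paulin's question on outer
automorphisms of Kazhdan groups by passing from semisimple to
\emph{non-semisimple} arithmetic lattices. We show that such
lattices also refute Connes' conjecture in both of these classes.
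On $\R^4$, set
$$\omega(x,y)=x_1y_3+x_2y_4-x_3y_1-x_4y_2,\qquad q(x)=x_1x_3+x_2x_4,$$
and let $\Sp_4$ be the group of $\omega$. For $n,n'\in\Z^4$ we have
\begin{equation}\label{e:q}
q(n+n')\equiv q(n)+q(n')+\omega(n,n')\pmod 2.
\end{equation}
Hence, for $\lambda\in\Sp_4(\Z)$, there is a unique
$d(\lambda)\in(\Z/2\Z)^4$ such that
\begin{equation}\label{e:d}
q(\lambda^{-1}n)-q(n)\equiv\omega(d(\lambda),n)\pmod 2
\qquad\text{for all }n\in\Z^4,
\end{equation}
and $d(\lambda\lambda')=d(\lambda)+\lambda d(\lambda')$. Let
$\Lambda$ be the kernel of $\Sp_4(\Z)\to\Sp_4(\Z/3\Z)$, and write
$(v,\lambda)$ for the affine map $x\mapsto\lambda x+v$.

\begin{thm}\label{t:pair}
The arithmetic lattices
$$\Gamma=\Lambda\ltimes\Z^4\quad\text{and}\quad
\Gamma'=\left\{(v,\lambda)\in\Lambda\ltimes\tfrac12\Z^4:\
2v\equiv d(\lambda)\bmod 2\right\}$$
of $\Sp_4(\R)\ltimes\R^4$ are torsion-free, finitely presented,
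ICC, and have Property~(T). They are not isomorphic, but
$L(\Gamma)\simeq L(\Gamma')$.
\end{thm}

The mechanism is as follows. The group $\Gamma'$ is a non-split
extension of $\Lambda$ by $\Z^4$. Its class is the obstruction to
lifting the action of $\Lambda$ on the torus $\R^4/\Z^4$ to the
theta line bundle. This bundle is measurably trivial, so the von
Neumann algebra does not see the obstruction.

The same bundle gives a counterpart, for factors, of Paulin's
question. Jones \cite{Jones} asked whether every automorphism of
the factor of an ICC Kazhdan group comes, up to an inner one, from
a character and an automorphism of the group. This fails by an
infinite margin for a very familiar group.

\begin{prop}\label{p:out}
The ICC Kazhdan group $\Sp_4(\Z)\ltimes\Z^4$ has finite
abelianization and finite outer automorphism group, whereas the
outer automorphism group of its von Neumann algebra has an element
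of infinite order.
\end{prop}

Popa \cite[Section~4]{Popa} proved that at most countably many ICC
Kazhdan groups can have the same factor, and an infinite family
with torsion is given in \cite{OAI1}. Our main result is that this
bound is attained by groups that are at once torsion-free, linear
in characteristic zero, and finitely presented.

\begin{thm}\label{t:family}
There are infinitely many pairwise non-isomorphic subgroups of
$\GL_{11}(\Q[t])$ that are torsion-free, finitely presented, ICC,
have Property~(T), and all have isomorphic von Neumann algebras.
\end{thm}

These groups are given explicitly by block matrices
(Definition~\ref{d:G}). All their properties but one are
established in Section~\ref{s:2}. The remaining one, finite
presentability, is proved in Section~\ref{s:3}, starting from a
finite presentation of $\SL_6(\Z[t])$.

\begin{rem}
In each of the two theorems, the groups are commensurable with one
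another. We do not know whether two torsion-free ICC Kazhdan
groups with isomorphic factors must be commensurable.
\end{rem}

\section{Proofs of everything but finite presentability in
Theorem~\ref{t:family}}\label{s:2}

We denote by $u_\gamma$ the canonical unitaries of a group von
Neumann algebra, and by $\textnormal{tr}$ its trace. The next
lemma is the uniqueness of the GNS representation.

\begin{lem}\label{l:gns}
Let $M$ be a von Neumann algebra with a faithful normal tracial
state $\textnormal{tr}$, and let $\pi$ be a homomorphism from a
group $G$ to the unitary group of $M$. If $\pi(G)$ generates $M$
and $\textnormal{tr}(\pi(g))=0$ for all $g\neq 1$, then $\pi$
extends to an isomorphism $L(G)\to M$.\qed
\end{lem}

We use freely that Property~(T) passes to quotients and
extensions, and that a lattice has it if and only if the ambient
group does. Also, a countable group has Property~(T) if all its
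isometric actions on Hilbert spaces have bounded orbits. See
\cite{BHV} for these facts. We need the following examples.

\begin{lem}\label{l:T}
\begin{itemize}
\item[(i)] The Lie group $\Sp_4(\R)\ltimes\R^4$ has Property~(T)
\textnormal{\cite[\S1.5]{BHV}}.
\item[(ii)] For $n\ge 3$, the group $\SL_n(\Z[t])$ is generated by
finitely many elementary matrices \textnormal{\cite{Suslin}}. It
has Property~(T) for $n\ge 4$ \textnormal{\cite{Sha06}}.
\item[(iii)] The pair $(\SL_2(\Z[t])\ltimes\Z[t]^2,\Z[t]^2)$ has
relative Property~(T) \textnormal{\cite{Sha99}}. Thus $\Z[t]^2$
has bounded orbits in every isometric action of the semidirect
product on a Hilbert space.\qed
\end{itemize}
\end{lem}

We first construct the isomorphisms of von Neumann algebras. Let
$\Sp_4(\Z)$ act on functions on $\R^4$ by
$(\lambda f)(x)=f(\lambda^{-1}x)$. For $v\in\R^4$, set
$\chi_v(x)=\exp(2\pi i\,\omega(v,x))$, so that
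$\lambda\chi_v=\chi_{\lambda v}$. With $\T^4=\R^4/\Z^4$, we
identify $L(\Z^4)$ with $L^\infty(\T^4)$ by $u_n\mapsto\chi_n$.

\begin{lem}\label{l:theta}
There is a Borel function $\theta$ of modulus one on $\R^4$ such
that
\begin{equation}\label{e:theta}
\theta(x+n)=\exp\big(\pi i(q(n)+\omega(n,x))\big)\,\theta(x)
\qquad(x\in\R^4,\ n\in\Z^4).
\end{equation}
For $w\in\R^4$ and $\lambda\in\Sp_4(\Z)$, the functions
$F_{w,\lambda}=\chi_w\cdot(\lambda\theta)/\theta$ satisfy
\begin{equation}\label{e:F}
F_{w+\lambda w',\,\lambda\lambda'}=F_{w,\lambda}\cdot\lambda F_{w',\lambda'}.
\end{equation}
If $2w\in\Z^4$ and $2w\equiv d(\lambda)\bmod 2$, then
$F_{w,\lambda}$ is $\Z^4$-periodic.
\end{lem}
\begin{proof}
Let $\varepsilon(n,x)$ be the exponential factor in
(\ref{e:theta}). By (\ref{e:q}),
$$\varepsilon(n+n',x)=\varepsilon(n,x+n')\,\varepsilon(n',x).$$
So (\ref{e:theta}) holds if we define
$\theta(x+n)=\varepsilon(n,x)$ for $x\in[0,1)^4$ and $n\in\Z^4$.
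Formula (\ref{e:F}) is immediate. Since
$\omega(\lambda^{-1}n,\lambda^{-1}x)=\omega(n,x)$, we have
$$\frac{F_{w,\lambda}(x+n)}{F_{w,\lambda}(x)}
=\exp\big(\pi i(\omega(2w,n)+q(\lambda^{-1}n)-q(n))\big).$$
By (\ref{e:d}), this equals $1$ when $2w\equiv d(\lambda)\bmod 2$.
\end{proof}

\begin{prop}\label{p:twist}
Let $Q$ be a countable group acting on a countable torsion-free
abelian group $A$. Let $\rho:Q\to\Sp_4(\Z)$ be a homomorphism, and
$j:\Z^4\to A$ an injective homomorphism such that
$j(\rho(h)n)=h\cdot j(n)$ for all $h\in Q$, $n\in\Z^4$. Then the
group
$$G^{j}=\left\{(v,h)\in Q\ltimes\tfrac12A:\
2v\equiv j(d(\rho(h)))\bmod 2A\right\}$$
satisfies $L(G^{j})\simeq L(Q\ltimes A)$.
\end{prop}
\begin{proof}
The set $G^j$ is a subgroup because $d$ is a cocycle. Being
injective, $j$ induces a normal embedding
$j_*:L^\infty(\T^4)\to L(A)\subset L(Q\ltimes A)$, with
$$j_*(\chi_n)=u_{j(n)},\qquad u_h\,j_*(f)\,u_h^*=j_*(\rho(h)f).$$
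Extend $j$ linearly to $\frac12\Z^4$. Given $(v,h)\in G^j$, choose
$w\in\frac12\Z^4$ such that $2w\equiv d(\rho(h))\bmod 2$. Then
$a=v-j(w)$ belongs to $A$, and $F_{w,\rho(h)}$ is a unitary of
$L^\infty(\T^4)$ by Lemma~\ref{l:theta}. Define
$$\pi(v,h)=u_a\;j_*(F_{w,\rho(h)})\;u_h.$$
Replacing $w$ by $w+n$, with $n\in\Z^4$, replaces $a$ by $a-j(n)$
and multiplies $F_{w,\rho(h)}$ by $\chi_n$. So $\pi$ is well
defined. For a product $(v,h)(v',h')$ we may use the elements
$w+\rho(h)w'$ and $a+h\cdot a'$. Since $L(A)$ is abelian,
(\ref{e:F}) then shows that $\pi$ is a homomorphism.

If $h\neq 1$, then $\pi(v,h)\in L(A)u_h$ has trace zero. If $h=1$,
then $v\in A$ and we can take $w=0$, so that $\pi(v,1)=u_v$; this
has trace zero unless $v=0$. The von Neumann algebra generated by
$\pi(G^j)$ thus contains $L(A)$. As $\pi(v,h)u_h^*$ is a unitary
of $L(A)$, it also contains every $u_h$. Lemma~\ref{l:gns}
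concludes the proof.
\end{proof}

To distinguish the groups, we show that $d$ does not lift to an
integral cocycle of $\Lambda$. We allow coefficients, as this is
needed for Theorem~\ref{t:family}. For $u\in\Z^4$, define
$\tau_u\in\Lambda$ by
$$\tau_u(x)=x+3\,\omega(u,x)\,u.$$

\begin{lem}\label{l:nolift}
Let $B$ be a torsion-free abelian group and $b\in B$. Suppose that
a map $c:\Lambda\to\Z^4\otimes B$ satisfies, for all
$\lambda,\lambda'\in\Lambda$,
$$c(\lambda\lambda')=c(\lambda)+\lambda c(\lambda')
\quad\text{and}\quad c(\lambda)\equiv d(\lambda)\otimes b\bmod 2.$$
Then $b\in 2B$.
\end{lem}
\begin{proof}
Extend $\omega$ to a pairing $\Z^4\times(\Z^4\otimes B)\to B$. Let
$u\in\Z^4$ be primitive, and let $w\in\Z^4$ be orthogonal to $u$
but not proportional to it. Then $\tau_u$ and $\tau_w$ commute, so
$(\tau_w-1)c(\tau_u)=(\tau_u-1)c(\tau_w)$. This reads
$$3w\otimes\omega(w,c(\tau_u))=3u\otimes\omega(u,c(\tau_w)).$$
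As $B$ is torsion-free, $\omega(w,c(\tau_u))=0$. Such vectors $w$
generate the orthogonal of $u$ in $\Z^4$. Completing $u$ to a
symplectic basis, we deduce that
$$c(\tau_u)=u\otimes b_u\quad\text{for some }b_u\in B.$$

Let $u_1,u_2$ be the first two vectors of the standard basis, and
$u_\pm=u_1\pm u_2$. Let $u$ be one of these four vectors. Then
$q(u)=0$, so (\ref{e:q}) gives
$$q(\tau_u^{-1}n)-q(n)\equiv\omega(u,n)^2\equiv\omega(u,n)\pmod 2.$$
Therefore $d(\tau_u)\equiv u$, and $b_u\equiv b\bmod 2B$.

These four transvections fix $u_1$ and $u_2$, and satisfy
$\tau_{u_+}\tau_{u_-}=\tau_{u_1}^2\tau_{u_2}^2$. Applying $c$, we
obtain
$$u_+\otimes b_{u_+}+u_-\otimes b_{u_-}
=2u_1\otimes b_{u_1}+2u_2\otimes b_{u_2}.$$
Adding the first two coordinates and dividing by $2$ yields
$b_{u_+}=b_{u_1}+b_{u_2}$. Hence $b\equiv 2b\bmod 2B$.
\end{proof}

\begin{rem}
The factor in (\ref{e:theta}) and the cocycle $d$ are classical in
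the theory of theta functions \cite{Igusa}. The resulting class in
$H^2(\Lambda,\Z^4)$ is of the kind studied by Charlap and Vasquez
\cite{CV}. Non-split extensions of $\Sp_{2g}(\Z)$ by $\Z^{2g}$
also occur in the study of mapping class groups of highly
connected manifolds \cite{Kra}. Quadratic functions modulo $2$
already play a role in the torsion counterexamples
\cite{OAI1,Zhou}. The new point here is that the extension becomes
invisible in the von Neumann algebra, through a discontinuous
function on a connected dual group.
\end{rem}

From now on, $R=\Z[t]$, and $\Sigma$ is the finite index subgroup
of $\SL_6(R)$ formed by the matrices $g$ such that
$g(0)\equiv I\bmod 3$.

\begin{lem}\label{l:tf}
The groups $\Lambda$ and $\Sigma$ are torsion-free and have no
nontrivial solvable normal subgroup. The $\Q$-linear span of
$\Lambda$ is $\Mat_{4\times4}(\Q)$.
\end{lem}
\begin{proof}
By Minkowski's lemma, the kernel of $\GL_n(\Z)\to\GL_n(\Z/3\Z)$ is
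torsion-free. This settles the case of $\Lambda$, and shows that
an element $g\in\Sigma$ of finite order has $g(0)=I$. The
eigenvalues of $g$ are roots of unity, so its characteristic
polynomial does not depend on $t$. Thus $g$ is unipotent of finite
order, and $g=I$.

Both groups meet every root subgroup nontrivially, so they are
Zariski dense in $\Sp_4$ and $\SL_6$ respectively. A solvable
normal subgroup is therefore contained in the finite centre of
$\Sp_4$ or $\SL_6$, hence is trivial. The last assertion holds
because $\Sp_4$ acts absolutely irreducibly on $\Q^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pair}]
Both groups have index $16$ in $\Lambda\ltimes\frac12\Z^4$. So they
are arithmetic lattices, hence finitely presented, and they have
Property~(T) by Lemma~\ref{l:T}(i). As extensions of $\Lambda$ by
$\Z^4$, they are torsion-free. Proposition~\ref{p:twist}, with
$Q=\Lambda$ and $j$ the identity, gives
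$L(\Gamma)\simeq L(\Gamma')$.

An element $(v,\lambda)\in\Gamma$ with finite conjugacy class
commutes with a positive power of every element. Using
translations, we get $\lambda=1$. Using the $\tau_u$, we then get
$\omega(u,v)=0$ for all $u$, so $v=0$. Thus $\Gamma$ is ICC. So is
$\Gamma'$, since $L(\Gamma')$ is a factor.

By Lemma~\ref{l:tf}, $\Z^4$ is the largest solvable normal
subgroup of both groups. If they were isomorphic, then
$\Gamma'\to\Lambda$ would have a homomorphic section
$\lambda\mapsto(v(\lambda),\lambda)$. The map $c=2v$ would
contradict Lemma~\ref{l:nolift} with $B=\Z$ and $b=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:out}]
Set $\Delta=\Sp_4(\Z)\ltimes\Z^4$. As above, it is ICC and has
Property~(T), so its abelianization is finite. An abelian normal
subgroup of $\Delta$ projects into $\{\pm I\}$. It cannot contain
an element $(v,-I)$, since it would then contain $2\Z^4$ as well.
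So $\Z^4$ is characteristic in $\Delta$.

An automorphism of $\Delta$ acts on $\Z^4$ by a matrix normalizing
$\Sp_4(\Z)$, hence multiplying $\omega$ by $\pm1$. When the sign is
$+$, we can compose with an inner automorphism so as to get the
identity on $\Z^4$, and therefore also on $\Sp_4(\Z)$. Modulo
conjugation by $\Z^4$, such automorphisms form the group
$H^1(\Sp_4(\Z),\Z^4)$. This group is finitely generated, and is
killed by $2$ because $-I$ is central. So $\Out(\Delta)$ is finite.

Now write $L(\Delta)=L^\infty(\T^4)\rtimes\Sp_4(\Z)$. By the proof
of Lemma~\ref{l:theta}, the functions $(\lambda\theta/\theta)^2$
are periodic, and they form a cocycle. By Lemma~\ref{l:gns}, there
is an automorphism $\alpha$ of $L(\Delta)$ fixing $L^\infty(\T^4)$
pointwise, with
$\alpha(u_\lambda)=(\lambda\theta/\theta)^2u_\lambda$.

Suppose that $\alpha^k$ is conjugation by a unitary $f$. The action
on $\T^4$ is essentially free, so $L^\infty(\T^4)$ is maximal
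abelian and contains $f$. Then
$f/\lambda f=(\lambda\theta/\theta)^{2k}$ for all $\lambda$, which
means that the function $f\theta^{2k}$ on $\R^4$ is
$\Sp_4(\Z)$-invariant. By Moore's theorem \cite{Moore}, a lattice
in $\Sp_4(\R)$ acts ergodically on every homogeneous space with
noncompact stabilizer, such as $\R^4-\{0\}$. So $f\theta^{2k}$ is
essentially constant, and $\theta^{2k}$ is essentially periodic.
By (\ref{e:theta}), this forces $k=0$.
\end{proof}

We pass to Theorem~\ref{t:family}. The aim is to place infinitely
many inequivalent copies of the module $\Z^4$ inside one finitely
presented Kazhdan group.

\begin{defn}\label{d:G}
For $r\in R$, let $G_r\subset\GL_{11}(\Q[t])$ be the set of
matrices, with blocks of size $4,6,1$,
$$\begin{pmatrix}
\lambda & X & Z\\
0 & g & Y\\
0 & 0 & 1
\end{pmatrix},$$
where $\lambda\in\Lambda$, $g\in\Sigma$, $X\in\Mat_{4\times6}(R)$,
$Y\in R^6$, and $Z\in\frac12R^4$ is subject to
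$$2Z\equiv r\,d(\lambda)\bmod 2R^4.$$
Let $H$ be the group of matrices of the same shape with entries in
$R$, in which $\lambda=I$ and $g$ is any element of $\SL_6(R)$.
\end{defn}

The upper right block of a product of two such matrices is
$Z+\lambda Z'+XY'$, and it follows that $G_r$ is a group. The
condition $\lambda\equiv I\bmod 2$ defines a subgroup of finite
index in $G_r$, which does not depend on $r$. The group
$H\cap G_0$ has finite index in $H$, and is normal in $G_0$ with
quotient $\Lambda$.

\begin{rem}
The group $H$ is the three-block version, over $\Z[t]$, of the
groups in \cite[Section~2]{Cor}, which go back to examples of Hall
and Abels. The action of the upper left block on the centre is the
one used there to produce outer automorphisms. Our proof of
Property~(T) follows Thom's for a similar group \cite{Thom}.
\end{rem}

\begin{prop}\label{p:G}
For every $r\in R$, the group $G_r$ is torsion-free, ICC, has
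Property~(T), and $L(G_r)\simeq L(G_0)$.
\end{prop}
\begin{proof}
The group $G_r$ is an extension of $\Lambda\times\Sigma$ by a group
of unipotent matrices, so it is torsion-free by Lemma~\ref{l:tf}.

We have $G_0=Q\ltimes A$, where $Q$ is defined by $X=0$, $Z=0$, and
$A\simeq\Mat_{4\times7}(R)$ is defined by $\lambda=I$, $g=I$,
$Y=0$. The action of $Q$ on $A$ is
$$(X\ \ Z)\mapsto\lambda\,(X\ \ Z)
\begin{pmatrix}g&Y\\0&1\end{pmatrix}^{-1}.$$
So, for $r\neq0$, the map $j(n)=(0\ \ rn)$ fulfills the assumptions
of Proposition~\ref{p:twist}, with $\rho$ given by the block
$\lambda$. The group $G^j$ is exactly $G_r$. Hence
$L(G_r)\simeq L(G_0)$.

Let $H$ act isometrically on a Hilbert space. By Lemma~\ref{l:T}(ii),
$\SL_6(R)$ has bounded orbits. Consider an elementary subgroup
$I+RE_{kl}$, where $E_{kl}$ is a matrix unit. If the position
$(k,l)$ is in the block $X$ or $Y$, this subgroup lies in the
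normal subgroup $R^2$ of a copy of $\SL_2(R)\ltimes R^2$ in $H$,
so it has bounded orbits by Lemma~\ref{l:T}(iii). An elementary
matrix in the block $Z$ is a commutator of two elementary matrices
in the blocks $X$ and $Y$. Thus $H$ is a product of finitely many
subgroups with bounded orbits, and has bounded orbits itself. So
$H$ has Property~(T). It follows that $H\cap G_0$, then $G_0$, and
then the commensurable groups $G_r$, have Property~(T).

Let $\gamma\in G_0$ have a finite conjugacy class. It commutes with
a positive power of each elementary matrix of $G_0$, hence with
$E_{kl}$ whenever $k\le 10$, $l\ge5$ and $k\neq l$. Commuting with
$E_{kl}$ means that the $k$-th column and the $l$-th row vanish off
the diagonal, and that $\gamma_{kk}=\gamma_{ll}$. So $\gamma$ has
$\lambda=I$, $g=I$, $X=0$ and $Y=0$. Using the $\tau_u$, we get
$Z=0$. Thus $G_0$ is ICC, and so is $G_r$ because $L(G_r)$ is a
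factor.
\end{proof}

\begin{prop}\label{p:distinct}
The groups $G_{t^k}$, $k\ge0$, are pairwise non-isomorphic.
\end{prop}
\begin{proof}
We first describe several subgroups of $G_r$ in terms of the
abstract group.

\begin{itemize}
\item Let $U$ be defined by $\lambda=I$ and $g=I$. By
Lemma~\ref{l:tf}, it is the largest solvable normal subgroup. In
the coordinates $(X,Y,Z)$, its commutator is
$$[(X,Y,Z),(X',Y',Z')]=(0,0,XY'-X'Y).$$
So its centre $C$ is the block $Z$, which we identify with $R^4$.

\item The kernel of the action of $G_r/U=\Lambda\times\Sigma$ on
$C$ is $\Sigma$, and the centralizer of $\Sigma$ in $G_r/U$ is
$\Lambda$. The preimage $K$ of this centralizer in $G_r$ is
defined by $g=I$.

\item The $R$-submodules of $C$ are exactly the subgroups $[W,U]$,
for subsets $W\subset U$. Indeed, these are submodules by the
commutator formula. Conversely, a submodule $D$ is obtained by
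taking for $W$ the set of all $(X,0,0)$ such that the columns of
$X$ lie in $D$.
\end{itemize}

Call a subgroup $D\subset C$ \emph{splitting} if it is normal in
$G_r$, the quotient $C/D$ is torsion-free, and the projection
$K/D\to K/U=\Lambda$ has a homomorphic section. Write $RD$ for the
submodule generated by $D$. By the above,
$$\nu(G_r)=\sup\{[C:2C+RD]:\ D\text{ is splitting}\}$$
only depends on the isomorphism class of $G_r$. We show that
$\nu(G_r)=16^k$ for $r=t^k$. Note that $16^k$ is the index of
$(2R+rR)^4$ in $C$.

The subgroup $D=r\Z^4$ is splitting. Indeed, $C/D$ is torsion-free,
and a section is given by $X=0$, $Y=0$ and
$Z=\frac12r\,d(\lambda)$, which is well defined modulo $D$. As
$2C+RD=(2R+rR)^4$, we get $\nu(G_r)\ge16^k$.

Conversely, let $D$ be any splitting subgroup. By Lemma~\ref{l:tf},
it is stable under $N\cdot\Mat_{4\times4}(\Z)$ for some integer
$N\ge1$. Since $C/D$ is torsion-free, it is stable under
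$\Mat_{4\times4}(\Z)$. So $D=J^4$, for an additive subgroup
$J\subset R$ such that $B=R/J$ is torsion-free.

Let $\sigma:\Lambda\to K/D$ be a homomorphic section. The block $Y$
defines a homomorphism $K/D\to R^6$. It vanishes on
$\sigma(\Lambda)$, because $\Lambda$ has Property~(T) and hence
finite abelianization. Let $c(\lambda)\in B^4=\Z^4\otimes B$ be
twice the block $Z$ of $\sigma(\lambda)$, taken modulo $J^4$. Since
$Y=0$, we have $c(\lambda\lambda')=c(\lambda)+\lambda c(\lambda')$.
By the definition of $G_r$, we also have
$c(\lambda)\equiv d(\lambda)\otimes b\bmod 2$, where $b$ is the
image of $r$ in $B$. Lemma~\ref{l:nolift} gives $r\in J+2R$.
Therefore $2C+RD$ contains $(2R+rR)^4$, and $\nu(G_r)\le 16^k$.
\end{proof}

Finite presentability is preserved by commensurability and by
extensions, and $\Lambda$ is finitely presented. So, in view of
Propositions~\ref{p:G} and~\ref{p:distinct},
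Theorem~\ref{t:family} will follow once we know that $H$ is
finitely presented.

\section{Finite presentability of $H$}\label{s:3}

The criterion of Abels used in \cite{Cor} concerns $S$-arithmetic
groups, and does not apply over $\Z[t]$. We argue directly, using
generators indexed by unimodular vectors, in the spirit of van der
Kallen's presentation of Steinberg groups \cite{vdK77}. Set
$S=\SL_6(R)$. Our starting point is the following known result.

\begin{thm}[see \cite{RS}]\label{t:RS}
The group $S$ is finitely presented.
\end{thm}
\begin{proof}[On the proof]
Rehmann and Soul\'e \cite{RS} show that the Steinberg group
$\textnormal{St}_n$ of a finitely generated commutative ring is
finitely presented for $n\ge4$. The map $\textnormal{St}_6(R)\to S$
is onto by Lemma~\ref{l:T}(ii). Since $6\ge\dim R+3$, its kernel is
$K_2(R)$ by the stability theorem of \cite{vdK76}. Finally,
$K_2(\Z[t])=K_2(\Z)$ by \cite{Quillen}, and this group has order
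two \cite{Milnor}.
\end{proof}

Let $e_1,\dots,e_6$ be the standard basis of row vectors, and
$f_1,\dots,f_6$ that of column vectors. The group $S$ acts on rows
by $g\cdot u=ug^{-1}$ and on columns by $g\cdot\xi=g\xi$. The
stabilizers of $e_1$ and of $f_1$ are isomorphic to
$\SL_5(R)\ltimes R^5$, so they are finitely generated. Below, the
indices $a,b$ range over $\{1,\dots,4\}$, and $i,j,k,l$ over
$\{1,\dots,6\}$.

\begin{defn}
Let $\tilde H$ be generated by $S$ and by five further elements
$x_1,\dots,x_4,y$, subject to the following relations.
\begin{itemize}
\item[(1)] Each $x_a$ commutes with the stabilizer of $e_1$, and
$y$ commutes with the stabilizer of $f_1$.
\end{itemize}
By (1), we can set $x_a\ang{g\cdot e_1}=gx_ag^{-1}$ and
$y\ang{g\cdot f_1}=gyg^{-1}$ for $g\in S$.
\begin{itemize}
\item[(2)] $x_a\ang{e_1}\,x_a\ang{e_2}=x_a\ang{e_1+e_2}$ and
$[x_a\ang{e_1},x_b\ang{e_2}]=1$.
\item[(3)] $y\ang{f_1}\,y\ang{f_2}=y\ang{f_1+f_2}$ and
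$[y\ang{f_1},y\ang{f_2}]=1$.
\item[(4)] $[x_a\ang{e_1},y\ang{f_2}]=1$.
\end{itemize}
\end{defn}

The group $\tilde H$ is finitely presented, by Theorem~\ref{t:RS}
and because (1) need only be imposed on generators of the
stabilizers. Define $p:\tilde H\to H$ as follows. It maps $S$
identically to the middle block, $x_a$ to the elementary matrix
with entry $1$ at position $(a,1)$ of the block $X$, and $y$ to the
elementary matrix with $Y=f_1$. Relations (1)--(4) hold in $H$, and
$p$ is onto.

\begin{prop}\label{p:fp}
The homomorphism $p$ is an isomorphism.
\end{prop}
\begin{proof}
We obtain a normal form in $\tilde H$ through three facts.

\begin{fact}
There are $S$-equivariant homomorphisms $u\mapsto x_a(u)$ and
$\xi\mapsto y(\xi)$, from the additive groups of rows and of
columns to $\tilde H$, with $x_a(e_1)=x_a$ and $y(f_1)=y$.
Moreover, $x_a(u)$ and $x_b(u')$ always commute.
\end{fact}
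\begin{proof}
Let $j\neq k$, and let $v,w$ be rows whose $j$-th and $k$-th
coordinates vanish. The pair $(e_j+v,e_k+w)$ is in the $S$-orbit of
$(e_1,e_2)$. So (2) gives
\begin{gather}
x_a\ang{e_j+v}\,x_a\ang{e_k+w}=x_a\ang{e_j+e_k+v+w},\label{e:sum}\\
[x_a\ang{e_j+v},x_b\ang{e_k+w}]=1.\label{e:com}
\end{gather}

Call $v$ \emph{short} if its support has at most two elements. For
such $v$, and distinct $j,k$ outside its support, applying
(\ref{e:sum}) to $(v,0)$ and to $(0,v)$ yields
\begin{equation}\label{e:def}
x_a\ang{e_j}^{-1}x_a\ang{e_j+v}=x_a\ang{e_k+v}\,x_a\ang{e_k}^{-1}.
\end{equation}
As at least three indices are available, this element depends
neither on $j$ nor on $k$. We denote it by $x_a(v)$.

Suppose that $v$ and $w$ are supported in a common two-element set,
and choose distinct $j,k$ outside this set. By (\ref{e:def}) and
(\ref{e:sum}),
\begin{align*}
x_a(v)\,x_a(w)
&=x_a\ang{e_j}^{-1}\,x_a\ang{e_j+v}\,x_a\ang{e_k+w}\,x_a\ang{e_k}^{-1}\\
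&=x_a\ang{e_j}^{-1}\,x_a\ang{e_j+v+w}\,x_a\ang{e_k}\,x_a\ang{e_k}^{-1}
=x_a(v+w).
\end{align*}
Next, $x_a(re_i)$ and $x_b(se_l)$ commute for all $r,s\in R$ and
all $i,l$. To see this, express them with distinct auxiliary
indices $j,k\notin\{i,l\}$ and apply (\ref{e:com}). Hence
$$x_a\Big(\sum_i r_ie_i\Big)=\prod_i x_a(r_ie_i)$$
defines a homomorphism, which agrees with the previous definition
on short vectors. The images of these four homomorphisms commute.
By (\ref{e:sum}), we have
$x_a(e_1)=x_a\ang{e_2}^{-1}x_a\ang{e_2+e_1}=x_a$.

It suffices to check equivariance for $g=I+sE_{kl}$ and $v=re_i$.
The row $g\cdot v$ is supported in $\{i,l\}$. If
$j\notin\{i,k,l\}$, then $g$ fixes $e_j$, so
$$g\,x_a(v)\,g^{-1}=x_a\ang{e_j}^{-1}x_a\ang{e_j+g\cdot v}=x_a(g\cdot v).$$
The argument for $y$ is the same, with (3) in place of (2).
\end{proof}

Let $N_i$ be the subgroup generated by $y(Rf_i)$ and the four
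subgroups $x_a(Re_i)$.

\begin{fact}
If $i\neq k$, then $N_i$ and $N_k$ commute.
\end{fact}
\begin{proof}
It remains to see that $x_a(re_i)$ commutes with $y(sf_k)$. By (4)
and equivariance, $x_a(u)$ commutes with $y(\xi)$ whenever
$(u,\xi)$ is in the $S$-orbit of $(e_1,f_2)$. This orbit contains
$(e_j,f_l)$ for all $j\neq l$. Choose $j,l$ so that $i,j,k,l$ are
distinct. The matrix $(I-rE_{ji})(I+sE_{kl})$ maps $(e_j,f_l)$ to
$(e_j+re_i,f_l+sf_k)$. So $x_a(e_j+re_i)$ commutes with
$y(f_l+sf_k)$ for all $r,s\in R$, including $r=0$ or $s=0$. The
result follows by additivity.
\end{proof}

\begin{fact}
There are homomorphisms $z_a$ from the additive group of $R$ to the
centre of $\tilde H$ such that $[x_a(re_i),y(sf_i)]=z_a(rs)$ for
all $i$ and all $r,s\in R$.
\end{fact}
\begin{proof}
Let $i,j,l$ be distinct. The matrix $(I-rE_{ji})(I+sE_{il})$ maps
$(e_j,f_l)$ to
$$(e_j+re_i,\ f_l+sf_i-rsf_j).$$
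So $x_a(e_j+re_i)$ commutes with $y(f_l+sf_i-rsf_j)$. It also
commutes with $y(f_l)$, hence with $y(sf_i-rsf_j)$. Since $N_i$ and
$N_j$ commute, this means that
$$[x_a(re_i),y(sf_i)]\cdot[x_a(e_j),y(-rsf_j)]=1.$$
Thus, for fixed $a$ and $i$, the first commutator only depends on
$rs$. It does not depend on $i$ either, since two given values of
$i$ can be compared with the same $j$. Call it $z_a(rs)$.

The element $z_a(r)$ belongs to every $N_i$, so it commutes with
every $N_k$. It also commutes with $I+sE_{kl}$, as one sees by
choosing $i\notin\{k,l\}$. Hence it is central. Finally,
$r\mapsto[x_a(e_1),y(rf_1)]$ is additive because its values are
central.
\end{proof}

By these facts, the subgroup generated by the $N_i$ is normalized
by $S$, and is abelian modulo the central subgroups $z_a(R)$.
Together with $S$, it generates $\tilde H$. So every element of
$\tilde H$ can be written as
$$\prod_a z_a(r_a)\cdot y(\xi)\cdot\prod_a x_a(u_a)\cdot g,
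\qquad g\in S.$$
Let $X$ be the matrix with rows $u_a$, and $Z$ the column with
entries $r_a$. The image of this element under $p$ is
$$\begin{pmatrix}
I & Xg & Z\\
0 & g & \xi\\
0 & 0 & 1
\end{pmatrix}.$$
If this is the identity, then $g=I$, and $\xi$ and all the $u_a$
and $r_a$ vanish. So $p$ is injective.
\end{proof}

Thus $H$ is finitely presented, and the proof of
Theorem~\ref{t:family} is complete.\qed

\end{document}
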